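\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\divx}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\title{H\"older continuity of the gradient of solutions to singular elliptic equations involving one-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that weak solutions to $-\beta\Delta_1u-\Delta_pu\ni f$ are locally of class $C^{1,\alpha}$, across the facet, for all $n\ge2$, $1<p<\infty$ and $f\in L^q$ with $q>n$. This answers a question left open by Tsubouchi; the gradient was previously known to be continuous. The $p$-Laplacian may be replaced by a general operator of the same growth. The difficulty is that the ellipticity ratio blows up at the facet. We overcome it by working in thin regions bounded by level sets of the solution, and by comparing these level sets with minimal surfaces. An explicit solution with a cusped facet shows that $\alpha$ cannot exceed $2/(3(p-1))$, even when $f=0$.
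\end{abstract}

\section{Introduction and main theorem}
Throughout the paper $n\ge2$, $1<p<\infty$, $\beta>0$, and $\Omega\subset\R^n$ is a bounded Lipschitz domain. We study interior regularity for the equation
\begin{equation}\label{model}
-\beta\divx(\nabla u/|\nabla u|)-\divx(|\nabla u|^{p-2}\nabla u)\ni f\quad\text{in }\Omega
\end{equation}
and for its generalization
\begin{equation}\label{general}
-\beta\divx(\nabla u/|\nabla u|)-\divx\nabla E(\nabla u)\ni f\quad\text{in }\Omega,
\end{equation}
in which $E$ is a convex function modelled on $|z|^p/p$.

\subsection{The model equation and our results}
Equation \eqref{model} is the Euler--Lagrange equation of
\[\int_\Omega\Bigl(\beta|\nabla u|+\frac1p|\nabla u|^p-fu\Bigr)dx.\]
It describes the flow of a Bingham fluid in a pipe when $p=2$, and a crystal surface when $p=3$. The one-Laplacian diffuses only along the level sets of $u$. As a result the ellipticity ratio is of order $1+\beta|\nabla u|^{1-p}$, which is unbounded near the facet $\{\nabla u=0\}$.

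Tsubouchi \cite{T21} proved local Lipschitz bounds for $f\in L^q$, $q>n$. He left open whether solutions are $C^{1,\alpha}$, even for smooth $f$ \cite[Section 1.2]{T21}, and later showed that they are $C^1$ \cite{T24}. We answer the question in the whole range of parameters.

\begin{theorem}\label{thm:model}
Let $f\in L^q(\Omega)$ with $n<q\le\infty$. Every weak solution to \eqref{model} belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$, where $\alpha=\alpha_*(1-n/q)$ and $\alpha_*=\alpha_*(n,p)>0$.
\end{theorem}

The factor $1-n/q$ is needed, as the functions $x_1+|x|^{1+a}$ with $1-n/q<a<1$ show near the origin. For smooth $f$, one-dimensional solutions suggest the exponent $\min\{1,1/(p-1)\}$. This guess is false for every $p>5/3$.

\begin{theorem}\label{thm:example}
For all $n$, $p$ and $\beta$, equation \eqref{model} with $f=0$ has a solution in $\R^n$ whose gradient is not locally H\"older continuous with any exponent greater than $\frac2{3(p-1)}$.
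\end{theorem}

In particular $C^{1,1}$-regularity fails in the Bingham case. Our $\alpha_*$ comes from a compactness argument, and we do not determine the best exponent.

\subsection{Our strategy}
A comparison argument reduces the problem to $f=0$. If the gradient has small size $\mu$, normalizing it leads to
\[\Delta_1v+h^2\Delta_pv\ni0,\qquad h=\mu^{(p-1)/2}.\]
Estimates for this equation on balls degenerate as $h\to0$. We replace balls by the sets
\[Q_r=\{x:\ |x|<r,\ |v(x)|<rh\}\]
and prove an alternative with a constant $\theta$ independent of $h$ (Proposition \ref{prop:alt}). If $|\nabla v|\le1$ in $Q_1$, then either $|\nabla v|\le1-\theta$ in $Q_\theta$, or $|\nabla v|\ge1/2$ in the ball $B_{\theta h}$. When this is iterated, a power of $h$ is lost only once, on returning from $Q_r$ to balls. This is why a H\"older modulus results.

We have no a priori control of the shape of $Q_r$. To prove the alternative we use two facts. The level sets of $v$ almost minimize perimeter, and the equation is uniformly elliptic in the coordinates $(x_1,\dots,x_{n-1},v/h)$ wherever $\nabla v$ is close to $e_n$. If the gradient bound does not improve, a logarithmic estimate in these coordinates forces the level sets to be flat. Barriers then show that they are equally spaced up to an error $o(h)$. A perturbation result (Proposition \ref{prop:flat}) turns this into a pointwise lower bound for the gradient.

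\subsection{General result}
We assume that $E\in C^1(\R^n)$ is convex, that $\nabla E$ is locally Lipschitz in $\R^n\setminus\{0\}$, and that for some $0<\lambda\le\Lambda$,
\begin{equation}\label{E}
E(0)=0,\quad\nabla E(0)=0,\quad\lambda|z|^{p-2}I\le\nabla^2E(z)\le\Lambda|z|^{p-2}I\ \text{ for a.e. }z.
\end{equation}
Up to the values of the constants, this is the class considered in \cite{T21}. Indeed, the Hessian bounds imposed there on smooth approximations $E^\epsilon$ pass to the limit. Conversely, the mollifications of a function satisfying \eqref{E} are such approximations.

\begin{theorem}\label{thm:main}
There is $\alpha_*=\alpha_*(n,p,\Lambda/\lambda)\in(0,1)$ with the following property. Let $u$ be a weak solution to \eqref{general} with $f\in L^q(\Omega)$, $n<q\le\infty$, and put $\alpha=\alpha_*(1-n/q)$. Then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$. For every ball $B_R\Subset\Omega$ with $R\le1$,
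\[|\nabla u(x)-\nabla u(y)|\le C\Bigl(\frac{|x-y|}R\Bigr)^\alpha\qquad(x,y\in B_{R/2}),\]
where $C$ depends only on $n,p,q,\beta,\lambda,\Lambda$ and an upper bound for $\|f\|_{L^q(B_R)}+R^{-n/p}\|\nabla u\|_{L^p(B_R)}$.
\end{theorem}
Theorem \ref{thm:model} is the case $E(z)=|z|^p/p$.

\subsection{Literature overview}
For $\beta=0$, $C^{1,\alpha}$-regularity is classical. We follow the usual division into a degenerate and a nondegenerate case, as in DiBenedetto \cite{DB83}.

For $\beta>0$, Lipschitz bounds are given in \cite{T21} and, under sharper assumptions on $f$, by Beck and Mingione \cite{BM}. Giga and Tsubouchi \cite{GiT} proved that convex solutions are $C^1$. Tsubouchi removed the convexity assumption \cite{T24} and also treated systems \cite{Tsys} and parabolic equations \cite{Tpar}. His method shows that $(|\nabla u|-\delta)_+\nabla u/|\nabla u|$ is H\"older continuous for each $\delta>0$, with estimates that degenerate as $\delta\to0$. The paper \cite{T24} allows general one-homogeneous densities in place of $|z|$, which we do not. On the other hand, it requires $\nabla^2E$ to be H\"older continuous away from the origin. Related continuity results for degenerate functionals are in \cite{DSS,CF,Mo,BDGP}. We know of no earlier H\"older estimate for the gradient of a general solution across the facet.

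Several of our tools have precedents. Intrinsic scaling is due to DiBenedetto \cite{DB93}. Cardaliaguet, Munoz and Porretta \cite{CMP} combined it with Lagrangian coordinates to prove H\"older continuity of the density in one-dimensional mean field games. Their Lagrangian equation is the formal limit of ours as $h\to0$ when $n=2$, and this analogy guided our choice of coordinates. Proposition \ref{prop:flat} is in the spirit of Savin's theorem on small perturbation solutions \cite{Sa}, which was applied to degenerate functionals in \cite{CF,Mo}. We prove it directly, since our reference function is only Lipschitz and $\nabla^2E$ may be discontinuous. The logarithmic test function is Moser's. The Legendre transformation behind Theorem \ref{thm:example} is a classical source of exact viscoplastic flows; see \cite{Cr}.

\subsection{Organization of the paper}
Section \ref{sec:basic} collects basic properties of solutions and of their level sets. In Section \ref{sec:iter} we state the two key propositions and deduce Theorem \ref{thm:main}. The propositions are proved in Section \ref{sec:key}, and Theorem \ref{thm:example} in Section \ref{sec:example}. The Appendix proves a lemma on almost minimal sets.

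\section{Definition and basic properties of weak solutions}\label{sec:basic}
We write $x=(x',x_n)$. Open balls in $\R^n$ and $\R^{n-1}$ are denoted by $B_r$ and $B'_r$, and $\cC_r=B'_r\times(-r,r)$.

\begin{definition}
A function $u\in W^{1,p}(\Omega)$ is a weak solution to \eqref{general} if there is a measurable field $Z$ with $|Z|\le1$ and $Z\cdot\nabla u=|\nabla u|$ a.e., such that $-\divx(\beta Z+\nabla E(\nabla u))=f$ in the sense of distributions.
\end{definition}

Replace $u,E,f$ by $u/k$, $E(k\,\cdot)/(\beta k)$, $f/\beta$, where $k^{p-1}=\beta/\lambda$. This allows us to assume from now on that $\beta=\lambda=1$. Constants depending only on $n,p,\Lambda$ are called \emph{universal}, and $c,C$ are universal unless we say otherwise. Integration of \eqref{E} along segments gives $c|z|^p\le E(z)\le C|z|^p$ and
\begin{align}
(\nabla E(z)-\nabla E(w))\cdot(z-w)&\ge c(|z|+|w|)^{p-2}|z-w|^2,\label{mono}\\
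|\nabla E(z)-\nabla E(w)|&\le C\bigl||z|^{p-2}z-|w|^{p-2}w\bigr|.\label{lip}
\end{align}

We quote three results from \cite{T21}.
\begin{itemize}
\item[(T1)] (Theorem 2.) For a weak solution, $B_R\Subset\Omega$, $R\le1$ and $0<\tau<1$,
\[\|\nabla u\|_{L^\infty(B_{\tau R})}\le C(n,p,q,\Lambda,\tau)\bigl(1+\|f\|_{L^q(B_R)}^{1/(p-1)}+R^{-n/p}\|\nabla u\|_{L^p(B_R)}\bigr).\]
\item[(T2)] (Corollary 1, Proposition 1.) The weak solutions are exactly the functions that minimize $\int(|\nabla u|+E(\nabla u)-fu)$ for their own boundary values.
\item[(T3)] (Section 3.2, Lemma 4.) Let $f=0$, and let $u^\epsilon$ minimize $\int(\sqrt{\epsilon^2+|\nabla w|^2}+E^\epsilon(\nabla w))$ in a ball, with the boundary values of a solution $u$. Here $\nabla^2E^\epsilon(z)$ is comparable to $(\epsilon^2+|z|^2)^{p/2-1}I$. Then the $u^\epsilon$ are smooth, satisfy the bound in (T1) uniformly, and converge to $u$ in $W^{1,p}$ along a subsequence.
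\end{itemize}

\subsection{Rescaled solutions}
\begin{definition}
Let $h>0$. A locally Lipschitz function $v$ is an \emph{$h$-solution} in an open set if
\[\divx\sigma=0,\qquad\sigma=Z+h^2\nabla E(\nabla v),\qquad|Z|\le1,\quad Z\cdot\nabla v=|\nabla v|,\]
for some $Z$ and some $E$ satisfying \eqref{E}. It is a \emph{subsolution} if instead $\divx\sigma\ge0$.
\end{definition}
Condition \eqref{E} is invariant under orthogonal maps and under $E\mapsto\mu^{-p}E(\mu\,\cdot)$. Hence, if $u$ is a $1$-solution, then
\begin{equation}\label{scale}
v(x)=\frac{u(x_0+rx)-t}{\mu r}\quad\text{is an $h$-solution with }h=\mu^{(p-1)/2}.
\end{equation}
The same change of variables with $\mu=1$ preserves $h$-solutions. By convexity, an $h$-solution is a local minimizer of
\[J_h(v)=\int\bigl(|\nabla v|+h^2E(\nabla v)\bigr)dx.\]
Let $b$ be a subsolution and $v$ a solution, with the same $h$ and $E$, in a bounded open set $O$. If both are continuous on $\overline O$, then
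\begin{equation}\label{comp}
\max_{\overline O}(b-v)=\max_{\partial O}(b-v).
\end{equation}
To see this, test with $(b-v-k)_+$ for $k>\max_{\partial O}(b-v)$ and use \eqref{mono}.

\subsection{Level sets}
Sets of finite perimeter, and inclusions between them, are understood up to null sets. By $\partial A$ we mean the support of $|D1_A|$. We call $A$ \emph{$\omega$-minimal} in an open set $U$ if
\[P(A;V)\le(1+\omega)P(A';V)\quad\text{whenever }A\triangle A'\Subset V\Subset U,\ V\text{ open}.\]

\begin{lemma}\label{lem:quasi}
Let $v$ be an $h$-solution in $U$ with $|\nabla v|^{p-1}\le1/h$. If $h$ is below a universal constant, then every set $A=\{v>t\}$ is $\sqrt h$-minimal in $U$.
\end{lemma}
\begin{proof}
We have $|\sigma|\le1+Ch$ and $\sigma\cdot\nabla v\ge|\nabla v|$. Let $\chi\in C_c^1(V;[0,1])$ equal $1$ near $A\triangle A'$, and put $v_\epsilon=\min\{1,(v-t)_+/\epsilon\}$. Then $\int\chi|\nabla v_\epsilon|\le-\int v_\epsilon\,\sigma\cdot\nabla\chi$. Letting $\epsilon\to0$, we get
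\[\int\chi\,d|D1_A|\le-\int_A\sigma\cdot\nabla\chi=-\int_{A'}\sigma\cdot\nabla\chi\le(1+Ch)P(A';V),\]
where the last step follows by mollifying $\sigma$. Now let $\chi\uparrow1_V$.
\end{proof}

We use three standard facts. The first two follow from the usual cut-and-paste comparisons; see \cite{DaS} and the proofs of \cite[Theorems 16.14 and 21.14]{Ma}.
\begin{itemize}
\item[(P1)] If $A$ is $1$-minimal in $U$, $x\in\partial A$ and $B=B_r(x)\Subset U$, then $\min\{|B\cap A|,|B\setminus A|\}\ge c(n)r^n$ and $P(A;B)\le C(n)r^{n-1}$.
\item[(P2)] If $A_j$ is $\omega_j$-minimal in $U$ and $\omega_j\to0$, then a subsequence converges in $L^1_{\rm loc}$ to a local perimeter minimizer $A$, and $|D1_{A_j}|\to|D1_A|$ weakly as measures.
\item[(P3)] If a local perimeter minimizer $A$ lies in a half-space and $\partial A$ touches the bounding hyperplane, then $A$ equals the half-space near the contact point.
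\end{itemize}
For (P3), the tangent cone is a half-space by \cite[Theorem 15.5]{Gi84}. The contact point is therefore regular, and the strong maximum principle applies.

The next lemma is a consequence of De Giorgi's regularity theory and is proved in the Appendix.

\begin{lemma}\label{lem:graph}
There is $\gamma=\gamma(n)\in(0,1)$, and for every $\eta>0$ there is $a=a(n,\eta)>0$, such that the following holds. Let $0<h\le a$, let $A$ be $\sqrt h$-minimal in $\cC_4$, and suppose that $\{x_n>a\}\subset A\subset\{x_n>-a\}$ in $\cC_4$. Then there is $g$ with $\|g\|_{C^{1,\gamma}(\overline{B'_1})}\le\eta$ such that
\[\{x_n>g(x')+\eta h\}\subset A\subset\{x_n>g(x')-\eta h\}\quad\text{in }B'_1\times(-4,4).\]
\end{lemma}

\subsection{Height functions}\label{sec:height}
Let $0<h\le1$, and let $v$ be a Lipschitz function with $|\nabla v-e_n|<3/4$. Its \emph{height function} $H$ is defined by
\[v\bigl(x',hH(x',s)\bigr)=hs.\]
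At corresponding points $\nabla v=T_h(\nabla H)$, where $T_h(\zeta)=(-h\zeta'/\zeta_n,1/\zeta_n)$. A change of variables gives
\begin{equation}\label{hodo}
J_h(v)=h^3\int G_h(\nabla H)\,dx'ds,\qquad G_h(\zeta)=h^{-2}\sqrt{1+h^2|\zeta'|^2}+\zeta_nE(T_h\zeta).
\end{equation}
The set $K_h=T_h^{-1}(B_{3/4}(e_n))$ is convex, because $T_h$ is projective. On it we have $c\le\zeta_n\le C$, $h|\zeta'|\le C$, and
\begin{equation}\label{unif}
|\nabla T_h|\le C,\qquad cI\le\nabla^2G_h\le CI,
\end{equation}
with constants independent of $h$. Indeed, the second derivative of the first term of $G_h$ in a direction $\xi$ is comparable to $|\xi'|^2$. That of the second term equals $\zeta_n\nabla^2E(T_h\zeta)[\nabla T_h\,\xi,\nabla T_h\,\xi]$, which is comparable to $h^2|\xi'|^2+\xi_n^2$.

\begin{lemma}\label{lem:nondeg}
There is a universal $\gamma_0\in(0,1)$ such that the following holds. If $0<h\le1$ and $v$ is an $h$-solution in $B_1$ with $|\nabla v-e|\le1/2$ for a unit vector $e$, then $\osc_{B_r}\nabla v\le Ch^{-2}r^{\gamma_0}$ for $0<r\le1$.
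\end{lemma}
\begin{proof}
We may assume that $e=e_n$, $v(0)=0$ and $r\le h/32$. Then $H$ is defined in $\cC_{1/8}$ and $|\nabla H|\le C/h$. By \eqref{hodo} it solves $\divx\nabla G_h(\nabla H)=0$. The De Giorgi--Nash theorem, applied to difference quotients, gives $[\nabla H]_{C^{\gamma_0}(\cC_{1/16})}\le C/h$. Points of $B_r$ correspond to points $(x',s)\in B_{2r/h}$, so the claim follows from \eqref{unif}.
\end{proof}

\section{Iteration scheme and the proof of Theorem \ref{thm:main}}\label{sec:iter}
The following two propositions are proved in Section \ref{sec:key}. Their constants do not depend on $h$.

\begin{proposition}\label{prop:flat}
There is a universal $\eta_0>0$ with the following property. Let $0<h\le1$, let $\ell\colon\R^n\to\R$ be Lipschitz with $|\nabla\ell-e_n|\le1/8$, and put $\cN_r=\{|x'|<r,\ |\ell(x)|<rh\}$. If $v$ is an $h$-solution in $\cN_1$ and $|v-\ell|\le\eta_0h$ there, then $|\nabla v-e_n|\le1/2$ a.e.\ in $\cN_{1/8}$.
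\end{proposition}

\begin{proposition}\label{prop:alt}
There is a universal $\theta\in(0,1/2)$ with the following property. Let $0<h\le\theta$, let $v$ be an $h$-solution in $B_1$ with $v(0)=0$, and put $Q_r=\{x\in B_r:|v(x)|<rh\}$. Assume that
\[|\nabla v|\le1\ \text{ in }Q_1,\qquad|\nabla v|^{p-1}\le1/h\ \text{ in }B_1.\]
Then at least one of the following holds:
\begin{itemize}
\item[\rm(i)] $|\nabla v|\le1-\theta$ in $Q_\theta$;
\item[\rm(ii)] $|\nabla v-e|\le1/2$ in $B_{\theta h}$ for some unit vector $e$.
\end{itemize}
\end{proposition}

\subsection{Reduction to small gradients}
This step uses only Proposition \ref{prop:flat}, and follows the pattern of \cite{CF,Mo}.

\begin{lemma}\label{lem:start}
Let $0<\mu_0<1\le M$, and let $u$ be a $1$-solution in $B_1$ with $|\nabla u|\le M$. There is $r_0=r_0(n,p,\Lambda,\mu_0,M)>0$ such that either $|\nabla u|\le\mu_0$ a.e.\ in $B_{r_0}$, or $|\nabla u-\mu e|\le\mu/2$ a.e.\ in $B_{r_0}$ for some $\mu\in[\mu_0,M]$ and some unit vector $e$.
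\end{lemma}
\begin{proof}
In this proof constants may depend on $\mu_0$ and $M$. Take $u^\epsilon$ from (T3) in $B_{7/8}$. In $B_{1/2}$, each directional derivative $\partial_eu^\epsilon$ solves a linear equation which is uniformly elliptic on $\{\partial_eu^\epsilon\ge\mu_0/2\}$. Testing with $\chi^2(\partial_eu^\epsilon-k)_+$ and letting $\epsilon\to0$ gives
\begin{equation}\label{DG}
\int\chi^2|\nabla(\partial_eu-k)_+|^2\le C\int|\nabla\chi|^2(\partial_eu-k)_+^2
\end{equation}
for $k\ge\mu_0/2$ and $\chi\in C_c^1(B_{1/2})$.

Suppose that $|\nabla u|\le\mu$ in $B_r$, where $r\le1/2$ and $\mu\in[\mu_0,M]$. Let $\eta\in(0,1/2)$ be small. Assume first that for some unit vector $e$,
\begin{equation}\label{meas}
|\{\partial_eu\le(1-\eta)\mu\}\cap B_{r/2}|<\eta|B_{r/2}|.
\end{equation}
Then $\fint_{B_{r/2}}|\nabla u-\mu e|^{2n}\le C\eta$. By Morrey's inequality, $|u-u(0)-\mu e\cdot x|\le C\eta^{1/(2n)}r$ in $B_{r/2}$. We fix $\eta$ so small that Proposition \ref{prop:flat} applies, after a rotation and the rescaling \eqref{scale} with radius $r/4$. (If $\mu>1$, take $h=1$ and absorb $\mu^{p-1}$ into $E$.) It gives $|\nabla u-\mu e|\le\mu/2$ in $B_{cr}$.

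Assume next that \eqref{meas} fails for every $e$. De Giorgi's oscillation lemma for functions satisfying \eqref{DG} (see \cite[Chapter 7]{Gi03}) gives $\delta>0$ such that $\partial_eu\le(1-\delta)\mu$ in $B_{r/4}$ for every $e$. Thus $|\nabla u|\le(1-\delta)\mu$ there. Starting from $r=1/2$ and $\mu=M$, we reach one of the two conclusions in a bounded number of steps.
\end{proof}

In the second case of the lemma, the ellipticity ratio in $B_{r_0}$ is at most $C\mu_0^{1-p}$ with $C$ universal. The De Giorgi--Nash theorem then gives
\begin{equation}\label{easy}
\osc_{B_r}\nabla u\le C(n,p,\Lambda,\mu_0)M(r/r_0)^{\gamma_1}\quad(r\le r_0),
\end{equation}
with $\gamma_1=\gamma_1(n,p,\Lambda,\mu_0)>0$. Since $\mu_0$ is arbitrary, the essential oscillation of $\nabla u$ tends to zero at every point. Hence \emph{every $h$-solution is of class $C^1$}. We shall use this in the proof of Proposition \ref{prop:alt}.

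\subsection{The homogeneous equation}
\begin{proposition}\label{prop:hom}
There is a universal $\alpha_0\in(0,1)$ such that every $1$-solution in $B_1$ with $|\nabla u|\le M$ satisfies
\[\osc_{B_r}\nabla u\le C(n,p,\Lambda,M)\,r^{\alpha_0}\qquad(0<r\le1).\]
\end{proposition}
\begin{proof}
Assume that $u(0)=0$ and $M\ge1$. Fix a universal $\mu_0\le1/16$ with $\mu_0^{(p-1)/2}\le\theta$. By Lemma \ref{lem:start} and \eqref{easy}, we may suppose that $|\nabla u|\le\mu_0$ in $B_{r_0}$. Fix a universal $N\ge p-1$ with $(1-\theta)^N\le\theta$, and set
\begin{gather*}
\mu_k=(1-\theta)^k\mu_0,\qquad h_k=\mu_k^{(p-1)/2},\qquad r_k=(\mu_k/\mu_0)^Nr_0,\\
S_k=\{x\in B_{r_k}:|u(x)|<\mu_kh_kr_k\}.
\end{gather*}
Suppose that
\begin{equation}\label{ind}
|\nabla u|\le\mu_i\quad\text{in }S_i\qquad(0\le i\le k),
\end{equation}
as is the case for $k=0$. Integration along rays from the origin shows that $B_{h_ir_i}\subset S_i$ for $i\le k$.

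We claim that $|\nabla u|\le\sqrt{\mu_k}$ in $B_{r_k}$. Let $i\le k$ be the least index with $\mu_i\le\sqrt{\mu_k}$. If $i=0$, the claim is clear. Otherwise $\mu_k<4\mu_i^2\le\mu_i^{3/2}$, so $r_k/r_i\le\mu_i^{N/2}\le h_i$. Then $B_{r_k}\subset S_i$, and the claim follows.

Consequently $u(r_kx)/(\mu_kr_k)$ satisfies the hypotheses of Proposition \ref{prop:alt} with $h=h_k$. If (i) holds, we obtain \eqref{ind} for $k+1$. Otherwise (ii) holds and we stop.

From now on constants may depend on $M$. Put $N_1=N+(p-1)/2$, so that $h_kr_k=r_0\mu_0^{-N}\mu_k^{N_1}$. If we never stop, then $\sup_{B_r}|\nabla u|\le Cr^{1/N_1}$ for all $r$. If we stop at $k$, the same bound holds for $r\ge\theta h_kr_k$. For smaller $r$ we apply Lemma \ref{lem:nondeg} in $B_{\theta h_kr_k}$. With $N_2=N_1+p-1$ it gives
\[\osc_{B_r}\nabla u\le\min\bigl\{\mu_k,\ C\mu_k^{-N_2}r^{\gamma_0}\bigr\}\le Cr^{\gamma_0/(N_2+1)}.\qedhere\]
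\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Here constants may depend on all the quantities listed in the theorem. Replacing $u$ by $u(Rx)/R$ multiplies $\|f\|_{L^q}$ by $R^{1-n/q}\le1$, so we may take $R=1$. By (T1), $|\nabla u|\le C$ in $B_{3/4}$. Put $\kappa=1-n/q$ and $\bar p=\max\{p,2\}$.

Consider balls centered at a point of $B_{5/8}$, and let $r\le1/8$. Let $v$ minimize $J_1$ in $u+W_0^{1,p}(B_r)$. Minimality gives $\fint_{B_r}|\nabla v|^p\le C$. By (T1) and (T2), $v$ is a $1$-solution with $|\nabla v|\le C$ in $B_{r/2}$. Proposition \ref{prop:hom} yields
\[\osc_{B_\rho}\nabla v\le C(\rho/r)^{\alpha_0}\qquad(\rho\le r/2).\]
By truncation, $v$ lies between the extreme values of $u$ on $\overline{B_r}$, so $|u-v|\le Cr$. Testing both equations with $u-v$ and using \eqref{mono}, we find
\[\fint_{B_r}(|\nabla u|+|\nabla v|)^{p-2}|\nabla u-\nabla v|^2\le Cr\fint_{B_r}|f|\le Cr^\kappa.\]
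H\"older's inequality now gives $\fint_{B_r}|\nabla u-\nabla v|\le Cr^{\kappa/\bar p}$; for $p<2$ we use here that $2-p<p$. Therefore
\[\fint_{B_\rho}\bigl|\nabla u-(\nabla u)_{B_\rho}\bigr|\le C(\rho/r)^{\alpha_0}+C(r/\rho)^nr^{\kappa/\bar p}.\]
For small $\rho$ choose $r$ with $\rho=r^{1+\epsilon}$, where $\epsilon=\kappa/(\bar p(n+\alpha_0))<1$. The right-hand side is then at most $C\rho^{\epsilon\alpha_0/2}$. Campanato's criterion proves the theorem with $\alpha_*=\alpha_0/(2\bar p(n+\alpha_0))$.\qed

\section{Local estimates uniform in $h$}\label{sec:key}
\subsection{Lipschitz envelopes and the proof of Proposition \ref{prop:flat}}
We enclose $v$ between two functions with the required gradient bound, and show that they coincide.

\underline{Step 1: the envelopes.} Let $\eta_0<1/128$. For $1/4\le t\le1/2$ and $x\in\cN_{3/4}$ put
\[v_t^+(x)=\max_{|y|\le h/8}\{v(x+y)-y_n-t|y|\},\qquad v_t^-(x)=\min_{|y|\le h/8}\{v(x+y)-y_n+t|y|\}.\]
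Since $\ell-x_n$ is $\frac18$-Lipschitz, we have
\[\ell-\eta_0h\le v_t^-\le v\le v_t^+\le\ell+\eta_0h,\]
and every extremal $y$ satisfies $|y|\le16\eta_0h<h/8$. We may therefore vary $x$ slightly while keeping the extremal point $x+y$ fixed. This shows that $v_t^\pm$ is locally Lipschitz and
\begin{equation}\label{env}
|\nabla v_t^\pm-e_n|\le t\ \text{ a.e.},\quad\text{with equality a.e.\ on }\{v_t^\pm\ne v\}.
\end{equation}

Let $\psi\le v_t^+$ be Lipschitz and equal to $v_t^+$ outside a compact subset of an open set $V\Subset\cN_{3/4}$. We claim that $J_h(v_t^+)\le J_h(\psi)$, with integrals taken over $V$. Indeed, $v_t^+$ is the supremum of a sequence $v_i$ of translates of $v$ plus constants, and these are local minimizers. Put $\psi_0=\psi$ and $\psi_i=\max\{\psi_{i-1},v_i\}$. Then
\[J_h(\psi_i)=J_h(\psi_{i-1})+J_h(v_i)-J_h(\min\{\psi_{i-1},v_i\})\le J_h(\psi_{i-1}).\]
As $\psi_i\to v_t^+$, lower semicontinuity proves the claim. In the same way, $v_t^-$ is minimal under upward perturbations.

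The height functions $H_t^\pm$ of $v_t^\pm$ are defined in $\cC_{1/2}$. By \eqref{hodo} and the minimality just proved,
\[\divx\nabla G_h(\nabla H_t^+)\le0\le\divx\nabla G_h(\nabla H_t^-).\]
In view of \eqref{unif}, every difference $H_t^--H_{t'}^+$ is a nonnegative subsolution of a linear equation in divergence form with universal ellipticity constants. Moreover, $H_t^+$ is nondecreasing and $H_t^-$ is nonincreasing in $t$.

\underline{Step 2: a measure estimate.} For $k\ge0$ set
\begin{gather*}
t_k=\tfrac12-2^{-k-2},\qquad r_k=\tfrac14+2^{-k-2},\qquad\tau_k=\tfrac13(r_k-r_{k+1}),\\
D_k=H^-_{t_k}-H^+_{t_k},\qquad d_k=\sup_{\cC_{r_k}}D_k.
\end{gather*}
Then $d_0\le4\eta_0$ and $D_{k+1}\le D_k$. We claim that, if $\frac32d_k\le\tau_k$, then
\begin{equation}\label{bad}
|\{D_{k+1}>0\}\cap\cC_{r_k-2\tau_k}|\le C16^kd_k^2.
\end{equation}

Write $t=t_{k+1}$. Let $S^\pm$ be the set of $(x',s)$ such that $v_t^\pm\ne v$ at $(x',hH_t^\pm(x',s))$. Almost everywhere on $S^+$ we have $|T_h(\nabla H_t^+)-e_n|=t_{k+1}$ by \eqref{env}, whereas $|T_h(\nabla H^-_{t_k})-e_n|\le t_k$. By \eqref{unif},
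\[|\nabla(H_{t_k}^--H_t^+)|\ge c2^{-k}\quad\text{a.e.\ on }S^+.\]
The subsolution $H_{t_k}^--H_t^+$ lies between $0$ and $d_k$ in $\cC_{r_k}$. Caccioppoli's inequality thus gives $|S^+\cap\cC_{r_k-\tau_k}|\le C16^kd_k^2$. Using $H_t^--H_{t_k}^+$, we get the same bound for $S^-$.

Now take $(x',s)\in\cC_{r_k-2\tau_k}\setminus S^+$ with $D_{k+1}(x',s)>0$. Put $x=(x',hH_t^+(x',s))$ and $\tilde s=v_t^-(x)/h$. Then $v(x)=hs$ and $0<s-\tilde s\le\frac32d_k$. Hence $(x',\tilde s)\in S^-\cap\cC_{r_k-\tau_k}$. For fixed $x'$, the map $s\mapsto\tilde s$ is increasing with slope at least $1/3$. So these points $(x',s)$ form a set of measure at most $3|S^-\cap\cC_{r_k-\tau_k}|$, and \eqref{bad} follows.

\underline{Step 3: iteration.} The local maximum principle for $D_{k+1}$ and \eqref{bad} give
\[d_{k+1}\le C2^{kn/2}\|D_{k+1}\|_{L^2(\cC_{r_k-2\tau_k})}\le Cb^kd_k^2,\qquad b=2^{2+n/2}.\]
If $\eta_0$ is small, induction shows that $d_k\le b^{-k}d_0$ and $\frac32d_k\le\tau_k$ for all $k$. Hence $H^+_{1/2}=H^-_{1/2}$ in $\cC_{1/4}$, and so $v^+_{1/2}=v=v^-_{1/2}$ in $\cN_{1/8}$. The conclusion follows from \eqref{env}.\qed

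\subsection{Comparison with minimal graphs}
\begin{lemma}\label{lem:trap}
There are universal constants $a_0\in(0,1/2)$ and $C_0\ge1$ with the following property. Let $0<h\le a_0$, and let $v$ be an $h$-solution in $\cC_4$ such that
\[|\nabla v|^{p-1}\le1/h,\qquad|\nabla v|\le1\ \text{ on }\{|v|<h\},\qquad\pm v\ge h\ \text{ on }\{\pm x_n\ge a_0\}.\]
Then there is a solution $\Gamma$ of the minimal surface equation in $B'_1$, with $|\Gamma|,|\nabla\Gamma|\le1/8$, such that in $\cC_{1/2}$,
\[v\ge0\ \text{ if }x_n\ge\Gamma(x')+C_0h,\qquad v\le0\ \text{ if }x_n\le\Gamma(x')-C_0h.\]
\end{lemma}
\begin{proof}
Fix a small $\eta=\eta(n)\le1/8$. For small $a_0$, Lemmas \ref{lem:quasi} and \ref{lem:graph} provide $g$ with $\|g\|_{C^{1,\gamma}}\le\eta$ and
\begin{equation}\label{g}
v\ge0\ \text{ if }x_n\ge g(x')+h,\qquad v\le0\ \text{ if }x_n\le g(x')-h.
\end{equation}
For $0\le\kappa\le\eta$ we solve
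\[-\divx\frac{\nabla\Gamma_\kappa}{\sqrt{1+|\nabla\Gamma_\kappa|^2}}=\kappa\ \text{ in }B'_1,\qquad\Gamma_\kappa=g\ \text{ on }\partial B'_1.\]
For small $\eta$ this is done by the contraction principle in $C^{1,\gamma}(\overline{B_1'})$, using \cite[Theorems 8.33 and 8.34]{GT} for the Laplacian. Together with interior Schauder estimates, this gives
\[\|\Gamma_\kappa\|_{C^{1,\gamma}}\le\tfrac18,\qquad|\Gamma_\kappa-\Gamma_0|\le C\kappa,\qquad|\nabla^2\Gamma_\kappa(x')|\le\frac C{1-|x'|}.\]

Define $\phi\in C^1(\R)$ by $\phi(0)=0$ and $\phi'(s)=2\min\{1,8s_-\}^{1/(p-1)}$, where $s_-=\max\{-s,0\}$. Thus $\phi\le0$, and $\phi=0$ on $[0,\infty)$. Also $\phi'=2$ on $(-\infty,-1/8]$, and $\phi>-1/4$ on $(-1/8,\infty)$. On $K=\{|x'|\le1-h,\ |x_n|\le1\}$ consider
\[b_\tau(x)=h\,\phi\Bigl(\frac{x_n-\Gamma_\kappa(x')-\tau}h\Bigr),\qquad Z_b=\frac{(-\nabla\Gamma_\kappa,1)}{\sqrt{1+|\nabla\Gamma_\kappa|^2}}.\]
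We have $Z_b\cdot\nabla b_\tau=|\nabla b_\tau|$ and $\divx Z_b=\kappa$. Since $(\phi')^{p-1}$ is bounded and Lipschitz, \eqref{lip} shows that $\nabla E(\nabla b_\tau)$ is Lipschitz on $K$ with constant $C/h$. Hence $b_\tau$ is a subsolution if we take $\kappa=C_1h$ with $C_1$ universal and large. This choice is admissible for small $a_0$.

Let $\tilde v=\max\{v,-h/2\}$ and $d(\tau)=\max_K(b_\tau-\tilde v)$. We claim that $d(3h)\le0$. Suppose not. As $d$ is continuous and tends to $-\infty$, there is $\tau\ge3h$ with $0<d(\tau)<h/4$. Let $x$ be any maximum point. Then $v(x)<0$, so $x_n<1$ and $\tilde v$ is $1$-Lipschitz near $x$. Moving upwards from $x$, we see that $\partial_nb_\tau(x)\le1$. Therefore
\[x_n>\Gamma_\kappa(x')+\tau-h/8,\qquad b_\tau(x)>-h/4.\]
The second inequality gives $v(x)>-h/2$, and in particular $x_n>-1$. If $|x'|=1-h$, then $\Gamma_\kappa(x')\ge g(x')-h/4$, and the first inequality contradicts \eqref{g}. So all maximum points lie in the open set $O=\operatorname{int}K\cap\{v>-h/2\}$. This contradicts \eqref{comp} and proves the claim.

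It follows that $v\ge0$ at the points of $K$ with $x_n\ge\Gamma_\kappa(x')+3h$. This is the first assertion, with $\Gamma=\Gamma_0$. The second follows by the same argument applied to $-v(x',-x_n)$ and $-g$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:alt}}
Suppose that the proposition is false. Then there are $\theta_j\to0$, $h_j\le\theta_j$ and $h_j$-solutions $v_j$ which satisfy the hypotheses but neither (i) nor (ii). We omit the index $j$; limits and $o(1)$ refer to $j\to\infty$. Recall that $v\in C^1$. Since (i) fails, after a rotation there is a point $\bar x\in Q_\theta$ with $\partial_nv(\bar x)>1-\theta$.

\underline{Step 1: most vertical lines cross the layer with slope almost one.} Fix $\rho\in(0,1/4]$. Call $x'\in B'_{1/4}$ \emph{good} if $\{x'\}\times(-\rho,\rho)$ contains a segment on which $1-\sqrt\theta<\partial_nv\le1$ and on which $v$ takes all values in $(-h/4,h/4)$. We claim that
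\begin{equation}\label{good}
|\{x'\in B'_{1/4}:x'\text{ is not good}\}|\to0.
\end{equation}

Put $w=\partial_nv$. On the open set $\cO=Q_1\cap\{w>1/2\}$ define
\[\Pi(x)=\Bigl(x',\frac{v(x)}h\Bigr),\qquad dm=\frac wh\,dx,\qquad X\varphi=\Bigl(\nabla'\varphi-\frac{\nabla'v}w\,\partial_n\varphi,\ \frac hw\,\partial_n\varphi\Bigr).\]
The map $\Pi$ is a local $C^1$-diffeomorphism, possibly not injective. In the local coordinates it provides, $m$ is Lebesgue measure and $X$ is the gradient. We extend $m$ by zero outside $\cO$. The coarea formula, Lemma \ref{lem:quasi} and (P1) give
\begin{equation}\label{mass}
m(Q_{3/4})\le\frac1h\int_{-h}^hP(\{v>t\};B_{3/4})\,dt\le C.
\end{equation}

For $\varphi\in W^{1,1}$ with compact support in $\cO$, let $\Pi_*\varphi(z)=\sum_{\Pi(x)=z}\varphi(x)$. A partition of unity shows that $\Pi_*\varphi\in W^{1,1}(\R^n)$ and
\begin{equation}\label{push}
\nabla\Pi_*\varphi=\Pi_*X\varphi,\qquad\int\Pi_*\varphi\,dz=\int\varphi\,dm.
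\end{equation}
We have $\Pi_*(|\varphi|^{2n/(n-1)})\le(\Pi_*\varphi^2)^{n/(n-1)}$. So the Euclidean Sobolev inequality for $\Pi_*\varphi^2$ yields
\begin{equation}\label{sob}
\|\varphi\|^2_{L^{2n/(n-1)}(m)}\le C\|\varphi\|_{L^2(m)}\|X\varphi\|_{L^2(m)}
\end{equation}
for all $\varphi\in W^{1,2}$ with compact support in $\cO$.

In $\cO$ the equation is locally uniformly elliptic. By difference quotients, $v\in W^{2,2}_{\rm loc}(\cO)$ and
\begin{equation}\label{lin}
\divx\partial_n\sigma=0,\qquad\partial_n\sigma=|\nabla v|^{-1}\mathsf P\nabla w+h^2\partial_n[\nabla E(\nabla v)],
\end{equation}
where $\mathsf P$ is the orthogonal projection onto $(\nabla v)^\perp$. The first $n-1$ components of $X$ are derivatives along a uniformly nondegenerate basis of $(\nabla v)^\perp$. Hence $|X\varphi|^2$ is comparable to $|\mathsf P\nabla\varphi|^2+h^2|\nabla\varphi|^2$. With \eqref{mono} and \eqref{lip} we obtain, a.e.\ in $\cO$,
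\begin{equation}\label{ell}
\partial_n\sigma\cdot\nabla w\ge c|Xw|^2,\qquad|\partial_n\sigma\cdot\nabla\varphi|\le C|Xw||X\varphi|.
\end{equation}
We use cutoffs $\chi(x)=\chi_0(x,v(x)/h)$ with $\chi_0\in C^1_c(B_{3/4}\times(-\frac34,\frac34))$. They satisfy $|X\chi|\le C\sup|\nabla\chi_0|$.

In $Q_1$ set
\[\phi=\Theta(w),\qquad\Theta(t)=\frac1L\Bigl(\log\frac{\sqrt\theta}{1+\theta-t}\Bigr)_+,\qquad L=\log\frac1{\sqrt\theta}.\]
Then $0\le\phi\le1$, $\phi$ vanishes where $w\le1-\sqrt\theta$, and $\phi(\bar x)\ge1/2$ for large $j$. Test \eqref{lin} with $\chi^2\Psi(w)$, where $\Psi(t)=((1+\theta-t)^{-1}-\theta^{-1/2})_+$. This function has compact support in $\cO$, and $\Psi^2\le\Psi'=(L\Theta')^2$. By \eqref{ell} and \eqref{mass},
\begin{equation}\label{log}
\int_{Q_{1/2}}|X\phi|^2dm\le CL^{-2}\to0.
\end{equation}
Next test with $\chi^2(\Theta(w)-k)_+\Theta'(w)$, where $k\ge0$. Since $\Theta$ is convex and nondecreasing, we get
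\[\int\chi^2|X(\phi-k)_+|^2dm\le C\int|X\chi|^2(\phi-k)_+^2dm.\]
Together with \eqref{sob}, De Giorgi's iteration on the sets $Q_r$ gives $\sup_{Q_{\rho/4}}\phi\le C_\rho\|\phi\|_{L^2(Q_{\rho/2},m)}$, with $C_\rho$ independent of $j$. As $\bar x\in Q_{\rho/4}$ for large $j$, we conclude that
\begin{equation}\label{lower}
\int_{Q_{\rho/2}}\phi\,dm\ge c_\rho>0.
\end{equation}

Choose $\zeta\in C^1_c((-\rho,\rho);[0,1])$ with $\zeta=1$ on $[-\rho/2,\rho/2]$. Put $\varphi=\zeta(x_n)\phi$, and let $\Phi=\Pi_*\varphi$ on $\cC_{1/4}$. The part of the support of $\varphi$ that lies over $\overline{\cC_{1/4}}$ is a compact subset of $\cO\cap Q_{1/2}$, so \eqref{push} applies there. Where $\phi>0$ we have $|\nabla'v|^2\le1-w^2\le2\sqrt\theta$. Hence
\[|X\varphi|\le|X\phi|+C_\rho(\theta^{1/4}+h).\]
By \eqref{mass} and \eqref{log}, $\int_{\cC_{1/4}}\Pi_*|X\varphi|\to0$. By Poincar\'e's inequality, $\Phi$ minus its mean tends to zero in $L^1(\cC_{1/4})$. By \eqref{lower}, this mean stays above a positive constant.

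For $x'\in B'_{1/4}$ let $I(x')$ be the set of $x_n\in(-\rho,\rho)$ with $x\in\cO$ and $|v(x)|<h/4$. Put
\[N(x')=\int_{I(x')}\frac wh\,dx_n,\qquad V(x')=\int_{I(x')}|\partial_n\varphi|\,dx_n.\]
Then $\int N\le C$ and $\int V\to0$, so $NV\to0$ in measure. Suppose that $x'$ is not good, and that $\varphi(x',\cdot)$ is locally absolutely continuous on $I(x')$, as it is for a.e.\ $x'$. On a maximal interval in $I(x')$ where $\varphi>0$, the function $v$ increases with slope greater than $1-\sqrt\theta$. It cannot satisfy $|v|=h/4$ at both ends, so $\varphi$ vanishes at one end. Thus $\varphi\le V(x')$ on $I(x')$, and
\[\int_{-1/4}^{1/4}\Phi(x',s)\,ds\le N(x')V(x').\]
Outside a set of $x'$ of measure $o(1)$, the left-hand side stays above a positive constant. This proves \eqref{good}.

\underline{Step 2: the layer is flat.} We show that, along a subsequence, there is $\rho_0>0$ such that for every $a>0$ and all large $j$,
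\begin{equation}\label{layer}
\pm v\ge h/8\quad\text{in }\cC_{\rho_0}\cap\{\pm x_n\ge a\}.
\end{equation}
Let $A_j$ be either of the sequences $\{v>h/8\}$ and $\{v>-h/8\}$. By Lemma \ref{lem:quasi} and (P2), a subsequence converges to a local perimeter minimizer $A$. The nonnegative measures $\mathfrak m_j=|D1_{A_j}|+D_n1_{A_j}$ converge weakly to $\mathfrak m=|D1_A|+D_n1_A$.

Over every good point, $\partial A_j$ has a point near which it is a $C^1$-graph with $A_j$ above it. By the area formula and \eqref{good},
\[\mathfrak m_j(K\times[-\rho,\rho])\ge2|K|-o(1)\]
for every compact $K\subset B'_{1/4}$ and every $\rho\in(0,1/4]$. Letting $j\to\infty$ and then $\rho\to0$ gives $\mathfrak m(K\times\{0\})\ge2|K|$. Since $|D1_A|\le\mathcal H^{n-1}$, it follows that $D1_A=e_n\mathcal H^{n-1}$ on the disc $B'_{1/4}\times\{0\}$.

Consequently the sets $A^+=\{x_n>0\}\setminus A$ and $A^-=\{x_n<0\}\cap A$ have zero trace on this disc, and in $B_{1/4}$,
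\[1_A=1_{\{x_n>0\}}-1_{A^+}+1_{A^-},\qquad|D1_A|=|D1_{\{x_n>0\}}|+|D1_{A^+}|+|D1_{A^-}|.\]
By the coarea formula, $1_A$ locally minimizes total variation. A better competitor for $A^+$ or $A^-$ would therefore give a contradiction, so both sets minimize perimeter in $B_{1/4}$. Because their traces vanish, (P3) shows that $0\notin\partial A^\pm$. Hence $A=\{x_n>0\}$ near the origin. Now \eqref{layer} follows from the $L^1$-convergence, (P1) and the continuity of $v$.

\underline{Step 3: the level sets are equally spaced.} Fix $\rho=\min\{\rho_0/5,1/20\}$, and replace $v$ by $v(\rho x)/\rho$ on $\cC_5$. The new function has the following properties.
\begin{itemize}
\item[(a)] $v(0)=0$, $|\nabla v|^{p-1}\le1/h$, and $|\nabla v|\le1$ on $\{|v|<2h\}$.
\item[(b)] For every $a>0$ and all large $j$, $\pm v\ge2h$ on $\{\pm x_n\ge a\}$.
\item[(c)] For $x'\in B'_5$ outside a set of measure $o(1)$, there is a segment in $\{x'\}\times(-1,1)$ on which $1-\sqrt\theta<\partial_nv\le1$ and $v$ takes all values in $(-2h,2h)$.
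\end{itemize}

Let $r\in(0,1/8)$ be a universal number, to be fixed below. Take $y'\in\overline{B'_{1/2}}$ and $s\in r\mathbb Z\cap[-1,1]$. For large $j$, Lemma \ref{lem:trap} applies to $(v((y',0)+rx)-hs)/r$. With (b), it gives a solution $\Gamma^s$ of the minimal surface equation, with $|\nabla\Gamma^s|\le1/8$, such that in $B'_{r/2}(y')\times(-1,1)$,
\begin{equation}\label{trap}
\pm(v-hs)\ge0\quad\text{if }\pm(x_n-\Gamma^s(x'))\ge C_0rh.
\end{equation}

The function $W=(\Gamma^s-\Gamma^0)/h$ solves a linear uniformly elliptic equation in divergence form in $B'_{r/2}(y')$. By \eqref{trap}, $W\ge-2C_0r$ if $s>0$, and $W\le2C_0r$ if $s<0$. On a segment from (c), the point where $v=hs$ has height within $C_0rh$ of $\Gamma^s(x')$. Hence
\[|W-s|\le2C_0r+o(1)\]
outside a set of measure $o(1)$. By Harnack's inequality, $W$ is bounded in $B'_{r/4}(y')$ uniformly in $j$. By the interior H\"older estimate, the functions $W$ are equicontinuous in $B'_{r/6}(y')$. Therefore $|W-s|\le3C_0r$ at every point of $B'_{r/8}(y')$, for large $j$. Over this ball, \eqref{trap} gives
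\begin{equation}\label{space}
\pm(v-hs)\ge0\quad\text{if }\pm(x_n-\Gamma^0(x')-hs)\ge4C_0rh,
\end{equation}
for all $s\in r\mathbb Z\cap[-1,1]$.

Apply Lemma \ref{lem:graph} to $\{v>0\}$ with $\eta=r$. Extend the resulting $g$ to an $r$-Lipschitz function on $\R^{n-1}$, and put $\ell(x)=x_n-g(x')$. For $x'\in B'_1$, the function $v(x',\cdot)$ has a zero within $rh$ of $g(x')$. By \eqref{space} with $s=\pm r$, all its zeros lie within $Crh$ of $\Gamma^0(x')$ when $x'\in B'_{r/8}(y')$. Thus $|g-\Gamma^0|\le Crh$ in that ball. Cover $\overline{B'_{1/2}}$ by finitely many such balls. If $r$ is small, then \eqref{space} and $v(0)=0$ give, for large $j$,
\[|v-\ell|\le C_2rh\ \text{ in }\{|x'|<1/2,\ |\ell|<h/2\},\qquad|\ell(0)|\le C_2rh.\]
Here $C_2$ is universal and independent of $r$.

Fix $r$ so that also $C_2r\le\min\{\eta_0/2,1/32\}$. Proposition \ref{prop:flat}, applied to $2v(x/2)$ and $2\ell(x/2)$, gives
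\[|\nabla v-e_n|\le1/2\quad\text{in }\{|x'|<1/16,\ |\ell|<h/16\}\supset B_{h/64}.\]
For the original function this bound holds in $B_{\rho h/64}$, which contains $B_{\theta h}$ for large $j$. So (ii) holds, a contradiction.\qed

\section{A solution with a cusped facet}\label{sec:example}
We prove Theorem \ref{thm:example}. By scaling and adding dummy variables, we may take $\beta=1$ and $n=2$. We identify $\R^2$ with $\mathbb C$.

\underline{Step 1: an ordinary differential equation.} Let $a(t)=1+t^{p-1}$. Since $a'$ is integrable at $0$, Picard iteration for $R'$ gives a solution $R\in C^1[0,\infty)\cap C^\infty(0,\infty)$ of
\[a(t)R'(t)=1+4\int_0^ta'(s)\frac{R(s)}s\,ds,\qquad R(0)=0,\]
with $R'>0$. (For $p=2$ it is $R=t+\frac32t^2$.) Thus $aR''=a'(4R/t-R')$. Writing $\epsilon=t^{p-1}$, we have as $t\to0$
\begin{equation}\label{exp}
R'=1+3\epsilon+O(\epsilon^2),\qquad R/t=1+\tfrac3p\epsilon+O(\epsilon^2).
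\end{equation}
The quotient $k=tR'/R$ lies in $(1,4)$ for small $t$. It satisfies
\[tk'=k-k^2+\frac{ta'}a(4-k),\]
so it remains in $(1,4)$. Hence $R''>0$ and $(R/t)'>0$. A finite limit of $R'$ at infinity would imply $R''\ge c/t$ for large $t$, which is impossible. So $R'$ and $R/t$ tend to infinity.

\underline{Step 2: the solution.} For $\xi=te^{i\vartheta}$ let $\Phi(\xi)=\frac12R(t)\sin2\vartheta$ and
\[Y(t,\vartheta)=\nabla\Phi(\xi)=e^{i\vartheta}\Bigl(\frac{R'}2\sin2\vartheta+i\,\frac Rt\cos2\vartheta\Bigr).\]
In the polar frame, the Hessian of $\Phi$ is
\begin{equation}\label{hess}
\begin{pmatrix}\frac12R''\sin2\vartheta&(R/t)'\cos2\vartheta\\(R/t)'\cos2\vartheta&-\frac a{2ta'}R''\sin2\vartheta\end{pmatrix},
\end{equation}
and its determinant is negative. The map $Y$ extends continuously to $t=0$ by $Y(0,\vartheta)=(\sin^3\vartheta,\cos^3\vartheta)$. This curve runs once clockwise around the astroid
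\[K=\{|x_1|^{2/3}+|x_2|^{2/3}\le1\}.\]
As $t\to\infty$, the curves $Y(t,\cdot)$ tend to infinity and have winding number $-1$. By degree theory, a point outside $K$ has exactly one preimage with $t>0$, and an interior point of $K$ has none. Since $Y$ is open for $t>0$, points of $\partial K$ have none either. So $\nabla\Phi$ is a diffeomorphism of $\R^2\setminus\{0\}$ onto $\R^2\setminus K$. Being proper, $Y$ is a homeomorphism up to $t=0$.

Define $u=0$ on $K$, and $u(x)=x\cdot\xi-\Phi(\xi)$ for $x=\nabla\Phi(\xi)$. Then $u\in C^1(\R^2)$, and outside $K$ we have $\nabla u=\xi$ and $\nabla^2u=(\nabla^2\Phi)^{-1}$. There the flux is $\sigma=a(t)e^{i\vartheta}$. Using components in the polar frame and \eqref{hess}, we find
\[\divx\sigma=\frac{a'(\nabla^2\Phi)_{22}+(a/t)(\nabla^2\Phi)_{11}}{\det\nabla^2\Phi}=0.\]
The flux is continuous up to $\partial K$, where it equals $e^{i\vartheta}$.

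It remains to define $Z$ in $K$. Let $\pi$ be the nearest-point projection onto the convex hull of the arc of $\partial K$ in the first quadrant. It maps the part of $K$ in that quadrant onto the arc. On this part let $\psi(x)$ be the arclength from $(0,1)$ to $\pi(x)$, and extend $\psi$ evenly in $x_1$ and $x_2$. Since $\pi$ does not increase lengths, $|\nabla\psi|\le1$. Put $Z=(-\partial_2\psi,\partial_1\psi)$ in $K$; this field is divergence free. On $\partial K$,
\[\psi(Y(0,\vartheta))=\tfrac32\sin^2\vartheta,\qquad\partial_\vartheta Y(0,\vartheta)=3\sin\vartheta\cos\vartheta\,(\sin\vartheta,-\cos\vartheta).\]
So the tangential gradient of $\psi$ is $(\sin\vartheta,-\cos\vartheta)$, and the normal trace of $Z$ equals that of $e^{i\vartheta}$. The two fields therefore join to a divergence-free field in $\R^2$. Hence $u$ solves \eqref{model} with $f=0$.

\underline{Step 3: the cusp.} By \eqref{exp}, for small $t$ and $\vartheta$,
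\[Y_1=O(|\vartheta|^3+\epsilon|\vartheta|),\qquad Y_2=1-\tfrac32\vartheta^2+\tfrac3p\epsilon+O(\epsilon^2+\vartheta^4).\]
For each small $t$ there is thus $\vartheta\in(0,2\sqrt\epsilon)$ with $Y_2=1$. The point $x=Y(t,\vartheta)$ satisfies $|x-(0,1)|\le Ct^{3(p-1)/2}$. Consequently
\[|\nabla u(x)-\nabla u(0,1)|=t\ge c\,|x-(0,1)|^{\frac2{3(p-1)}}.\]
Letting $t\to0$ proves the theorem.\qed

\appendix
\section{Proof of Lemma \ref{lem:graph}}
Constants in this section depend only on $n$. We use the regularity theorem for almost minimizers in the following form \cite[Theorems 24.1 and 26.3]{Ma}. Suppose that $F$ satisfies $P(F;B)\le P(F';B)+\epsilon^2|F\triangle F'|$ whenever $F\triangle F'\Subset B$, where $B=B_{1/4}(y)$ and $y\in\partial F$. Suppose also that $\partial F\cap B$ lies within distance $\epsilon$ of a hyperplane. If $\epsilon$ is small, then in $B_c(y)$ the set $\partial F$ is the graph of a function whose gradient has $C^{1/4}$-seminorm at most $C\epsilon$. (The smallness of the excess required in the cited theorems follows from that of $\epsilon$ by compactness.)

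\underline{Step 1: decay of flatness.} Put $\omega=\sqrt h$. For $x\in\partial A\cap\cC_2$ and $r\le1$ let
\[\epsilon(x,r)=\min_{|\nu|=1}\ \sup_{y\in\partial A\cap B_r(x)}\frac{|(y-x)\cdot\nu|}r.\]
We claim that there is $\tau\in(0,1)$ such that
\begin{equation}\label{decay}
\epsilon(x,\tau r)\le\tfrac12\epsilon(x,r)+C\omega^{1/(2n)}
\end{equation}
whenever $\epsilon(x,r)$ and $\omega$ are small. By scaling take $x=0$ and $r=1$. Let $F$ minimize $P(F;B_{7/8})+\sqrt\omega\,|F\triangle A|$ among the sets that agree with $A$ outside $B_{3/4}$. Then
\[\sqrt\omega\,|F\triangle A|\le P(A;B_{7/8})-P(F;B_{7/8})\le\omega P(F;B_{7/8})\le C\omega.\]
Both sets satisfy density estimates in $B_{3/4}$, by (P1) and \cite[Theorem 21.11]{Ma}. Hence in $B_{1/2}$ each of $\partial A$ and $\partial F$ lies within distance $C\omega^{1/(2n)}$ of the other. The theorem quoted above applies to $F$ at a point $y$ with $|y|\le C\omega^{1/(2n)}$, with $\epsilon=\epsilon(0,1)+C\omega^{1/(2n)}$. It gives
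\[\epsilon(0,\tau)\le C\tau^{1/4}\epsilon(0,1)+C\tau^{-1}\omega^{1/(2n)}.\]
This is \eqref{decay} for a suitable $\tau$.

We have $\epsilon(x,1)\le2a$. Iterating \eqref{decay} yields $\epsilon(x,r)\le C(ar^\gamma+h^{1/(4n)})$ for some $\gamma\in(0,1/(8n)]$. Therefore
\[\epsilon(x,r)\le\delta r^\gamma\quad(h\le r\le1),\qquad\delta=Ca^{1/(8n)}.\]

\underline{Step 2: construction of $g$.} Remove an optimal slab from $B_r(x)$. By (P1), one of the two remaining caps lies in $A$ and the other in its complement. Let $\nu(x,r)$ be the normal of the slab that points towards $A$. Comparing caps gives $|\nu(x,1)-e_n|\le C\delta$ and
\[|\nu(x,r)-\nu(x,r')|\le C\delta r^\gamma\qquad(\max\{h,r/2\}\le r'\le r).\]
Summing over dyadic scales, we get $|\nu(x,r)-e_n|\le C\delta$ for $h\le r\le1$. In particular, $|y_n-x_n|\le C\delta(|y'-x'|+h)$ for all $y\in\partial A$ with $|y'-x'|\le1/4$.

Every vertical line over $B'_3$ meets $\partial A$. It follows that for $x'\in B'_2$ and $h\le r\le1/4$ there is an affine function $l_{x',r}$ with $|\nabla l_{x',r}|\le C\delta$ and
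\begin{equation}\label{affine}
|y_n-l_{x',r}(y')|\le C\delta r^{1+\gamma}\quad\text{for all }y\in\partial A\text{ with }|y'-x'|\le r.
\end{equation}
Let $g$ be the mollification of $y'\mapsto\max\{y_n:y\in\partial A\}$ with a radial kernel supported in $B'_h$. By \eqref{affine} with $r=h$,
\begin{gather*}
|g(x')-l_{x',h}(x')|\le C\delta h^{1+\gamma},\qquad|\nabla g(x')-\nabla l_{x',h}|\le C\delta h^\gamma,\\
|\nabla^2g(x')|\le C\delta h^{\gamma-1}.
\end{gather*}
Comparing the affine functions in \eqref{affine} at dyadic scales gives
\[|\nabla l_{x',h}-\nabla l_{y',h}|\le C\delta|x'-y'|^\gamma\quad\text{if }|x'-y'|\ge h.\]
For $|x'-y'|<h$ we use the bound on $\nabla^2g$ instead. Thus $\|g\|_{C^{1,\gamma}(\overline{B'_1})}\le C\delta$, and over $B'_1$ the set $\partial A$ lies in $\{|x_n-g(x')|\le C\delta h\}$. The function $1_A$ is constant on each side of this layer, with values determined by the hypothesis. Choosing $a$ so that $C\delta\le\eta$ completes the proof.\qed

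\begin{thebibliography}{99}
\bibitem{BM} L. Beck and G. Mingione, Lipschitz bounds and nonuniform ellipticity, \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{BDGP} V. B\"ogelein, F. Duzaar, R. Giova and A. Passarelli di Napoli, Higher regularity in congested traffic dynamics, \emph{Math. Ann.} 385 (2023).
\bibitem{CMP} P. Cardaliaguet, S. Munoz and A. Porretta, Free boundary regularity and support propagation in mean field games and optimal transport, arXiv:2308.00314.
\bibitem{CF} M. Colombo and A. Figalli, Regularity results for very degenerate elliptic equations, \emph{J. Math. Pures Appl.} 101 (2014).
\bibitem{Cr} R. V. Craster, Solutions for Herschel--Bulkley flows, \emph{Quart. J. Mech. Appl. Math.} 48 (1995).
\bibitem{DaS} G. David and S. Semmes, Quasiminimal surfaces of codimension 1 and John domains, \emph{Pacific J. Math.} 183 (1998).
\bibitem{DSS} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, \emph{Duke Math. J.} 151 (2010).
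\bibitem{DB83} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Anal.} 7 (1983).
\bibitem{DB93} E. DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, 1993.
\bibitem{GiT} Y. Giga and S. Tsubouchi, Continuity of derivatives of a convex solution to a perturbed one-Laplace equation by $p$-Laplacian, \emph{Arch. Ration. Mech. Anal.} 244 (2022); arXiv:2108.10049.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{Gi84} E. Giusti, \emph{Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.
\bibitem{Gi03} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.
\bibitem{Ma} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem{Mo} C. Mooney, Minimizers of convex functionals with small degeneracy set, \emph{Calc. Var. Partial Differential Equations} 59 (2020); arXiv:1903.03103.
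\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem{T21} S. Tsubouchi, Local Lipschitz bounds for solutions to certain singular elliptic equations involving the one-Laplacian, \emph{Calc. Var. Partial Differential Equations} 60 (2021); arXiv:2007.05662. Numbering refers to the arXiv version.
\bibitem{T24} S. Tsubouchi, Continuous differentiability of a weak solution to very singular elliptic equations involving anisotropic diffusivity, \emph{Adv. Calc. Var.} 17 (2024); arXiv:2208.14640.
\bibitem{Tsys} S. Tsubouchi, A weak solution to a perturbed one-Laplace system by $p$-Laplacian is continuously differentiable, \emph{Math. Ann.} 388 (2024).
\bibitem{Tpar} S. Tsubouchi, Continuity of the spatial gradient of weak solutions to very singular parabolic equations involving the one-Laplacian, arXiv:2306.06868.
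\end{thebibliography}
\end{document}
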